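\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman*)}
\usepackage{hyperref}

\newcommand{\IS}{\textnormal{\textsf{IndependentSet}}}
\newcommand{\VC}{\textnormal{\textsf{VertexCover}}}
\newcommand{\fc}{\operatorname{fc}_{+}}
\newcommand{\fcp}{\operatorname{fc}_{\oplus}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\PSD}{\mathbb{S}_{+}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sat}{sat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Tight LP and SDP inapproximability of\\ Independent Set and Vertex Cover}
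\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the tradeoff between size and approximation factor for LP and SDP formulations of \IS{} that may depend on the graph. For every fixed $0<\varepsilon<1/2$, the worst-case size needed for a factor of $n^{1/2-\varepsilon}$ on $n$-vertex graphs is $2^{n^{2\varepsilon+o(1)}}$, both for LPs and for SDPs. In particular, the known $O(\sqrt n)$-approximate LP of linear size has the optimal exponent, even among polynomial-size SDPs. For instances of maximum degree $\Delta$ we obtain an exponential lower bound for a factor of $\Omega(\Delta/\log^4\Delta)$. Combining our method with a recent reduction of OpenAI, we also show that SDP formulations of \VC{} need size $2^{n^{\Omega(1)}}$ for any fixed factor below $2$.
\end{abstract}

\section{Introduction}

How well can a small linear program (LP) or semidefinite program (SDP) approximate \IS{} or \VC? We study this question in the non-uniform model of Braun, Pokutta and Zink~\cite{BPZ}. A graph $G$ on $n$ vertices is fixed, and the feasible region may depend on $G$ in any way. An instance is an induced subgraph of $G$, and it may only influence the objective function. We write all approximation factors as numbers $g\ge1$.

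By \cite[Theorem~5.3]{BPZ}, LPs need size $n^{\Omega(\log n/\log\log n)}$ to achieve a factor of $2-\varepsilon$ for \IS{} or $\frac32-\varepsilon$ for \VC. For SDPs the same theorem gives factors of about $1.138$ and $1.121$, conditional on a conjecture about \textsf{MaxCUT}. Later work has reached every constant factor for \IS. On the other side, every graph has an $O(\sqrt n)$-approximate LP of linear size. We show that this exponent $1/2$ is the right one, and we find the cost of every smaller exponent.

\subsection*{Related work}

The LP bounds of \cite{BPZ} come from those of \cite{CLRS} for constraint satisfaction problems (CSPs), through the conflict graph of \cite{FGLSS}. Bazzi, Fiorini, Pokutta and Svensson~\cite{Bazzi} improved the factor to $2-\varepsilon$ for LP formulations of \VC, and to any constant for LP and SDP formulations of \IS. They also derived the $O(\sqrt n)$-approximate LP from work of Feige and Jozeph~\cite{FJ}. The lifting theorem of \cite{KMR} raises their LP size bounds to $2^{n^{\Omega(1)}}$. For exact LP formulations of \IS, a bound of $2^{\Omega(n/\log n)}$ was proved in \cite{GJW}. Polynomial factors were obtained in \cite{BFPS,BM}, but only for LPs whose feasible region does not depend on the graph. The case of a fixed graph was raised as an open question in \cite{BFPS}.

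Two recent papers are closest to ours. Kothari and Lin~\cite{KL} improve the SDP lower bounds of \cite{LRS} for \textsf{Max-3-XOR} and related CSPs on $m$ variables to $\exp(\Omega(m/\log^2m))$. They apply noise to one factor of a psd factorization and construct a rectangular square root of it with small Fourier tail. Section~\ref{sec:noise} follows the same plan, with a different construction of the square root. The paper \cite{BI} obtains exponential LP and SDP lower bounds from bounded independence, and the idea of using bounded independence for this purpose is theirs. Its Theorem~B.1 treats \IS{} on bounded degree graphs for every \emph{fixed} factor, and is the strongest earlier result for this problem known to us. Our comparison is with that theorem. We could not consult the full text of \cite{BI}, and its methods may overlap further with Section~\ref{sec:noise}.

Random CSPs whose predicates are cosets of a linear code, and their conflict graphs, were used by Tulsiani~\cite{Tul} for lower bounds in the Lasserre hierarchy. The factor $\Delta/\log^4\Delta$ is the one in Chan's NP-hardness result~\cite{Chan}. NP-hardness of approximating \VC{} within $2-\varepsilon$ was recently proved in \cite{OAI}.

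\subsection*{Contribution}

None of the results below uses a complexity assumption.

\begin{enumerate}[leftmargin=2em]
\item \textbf{Tradeoff for \IS.} For every $n$ there is a single $n$-vertex graph on which a factor of $g$ requires SDPs of size $2^{n/g^{2+o(1)}}$, simultaneously for all $g$ up to $n^{1/2-o(1)}$ (Theorem~\ref{thm:IS}). LPs of size $O(n)+2^{O(n\log g/g^2)}$ suffice on every graph in this range (Proposition~\ref{prop:upper}). For instances of maximum degree $\Delta$, a factor of $\Omega(\Delta/\log^4\Delta)$ requires exponential size (Theorem~\ref{thm:degree}).

\item \textbf{A lower bound for fixed scopes of growing arity.} To reach the exponent $1/2$ we use about $gm$ constraints on about $m$ variables, each of arity about $\log g$, and the graph can only afford about $g$ vertices per constraint. Hence all instances must have the same scopes and differ only in their right-hand sides. Theorem~\ref{thm:average} bounds the psd rank in this setting, and loses only a factor of $O(\log g)$ in completeness. It rests on an inequality for Schatten norms that tensorizes (Lemma~\ref{lem:gram}).

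\item \textbf{SDP inapproximability of \VC.} A factor of $2-\varepsilon$ requires SDPs of size $2^{n^{\delta}}$, where $\delta=\delta(\varepsilon)>0$ (Theorem~\ref{thm:VC}). To our knowledge this factor was previously known only for LPs. The soundness analysis is imported from \cite{OAI}. What we add is that the graphs of that reduction fit into one fixed graph, to which Theorem~\ref{thm:average} applies.
\end{enumerate}

Parts (i) and (ii) use only the factorization theorem and textbook facts. The table lists inapproximability factors, with the factors achieved by polynomial-size LPs in the last column.

\begin{center}\small
\begin{tabular}{l|c|c|c|c|c}
& \multicolumn{2}{c|}{Earlier} & \multicolumn{2}{c|}{Here (LP and SDP)} & Achievable\\
Problem & \cite{BPZ} (LP) & \cite{Bazzi,BI} & factor & size & (LP)\\
\hline\hline
\IS & $2-\varepsilon$ & $\omega(1)$ & $n^{1/2-\varepsilon}$ & $2^{n^{2\varepsilon-o(1)}}$ & $O(\sqrt n)$\\
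$\IS_\Delta$ & $2-\varepsilon$ & unbounded in $\Delta$ & $\Omega(\Delta/\log^4\Delta)$ & $2^{n/\Delta^{12}}$ & $\Delta+1$\\
\VC & $\frac32-\varepsilon$ & $2-\varepsilon$ (LP) & $2-\varepsilon$ & $2^{n^\delta}$ & $2$
\end{tabular}
\end{center}

\section{Optimization problems}

We recall the model of \cite{BPZ}. We write $\alpha(H)$ for the independence number of $H$, $\log$ for the binary logarithm, and $\PSD^r$ for the cone of real psd $r\times r$ matrices.

\begin{definition}[\IS{} and \VC]
The instances of $\IS(G)$ and $\VC(G)$ are the induced subgraphs $H$ of $G$, and the objective function is $\val_H(X)=|X\cap V(H)|$. In $\IS(G)$ it is maximized over the independent sets $X$ of $G$. In $\VC(G)$ it is minimized over the vertex covers $X$ of $G$. A subscript $\Delta$ restricts the instances to those of maximum degree at most $\Delta$.
\end{definition}

\begin{definition}[Formulations]
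Let $C,S$ be real functions on the instances of a maximization problem $\mathcal P$, and call $H$ \emph{sound} if $\max\val_H\le S(H)$. A \emph{$(C,S)$-approximate formulation} consists of a convex set $K$, a point $y^X\in K$ for each feasible solution $X$, and an affine function $w^H$ for each sound instance $H$, such that
\[
w^H(y^X)=\val_H(X)\qquad\text{and}\qquad w^H\le C(H)\text{ on }K.
\]
For minimization problems the two inequalities become $\min\val_H\ge S(H)$ and $w^H\ge C(H)$. It is an \emph{LP formulation of size $r$} if $K$ is given by $r$ linear inequalities, and an \emph{SDP formulation of size $r$} if $K$ is an affine section of $\PSD^r$. The least sizes are denoted by $\fc(\mathcal P,C,S)$ and $\fcp(\mathcal P,C,S)$.
\end{definition}

We write $\fcp(\mathcal P,\tau,\sigma)$ when $C(H)=\tau|V(H)|$ and $S(H)=\sigma|V(H)|$. For \IS{} we write $\fcp(\mathcal P;g)$ when $C(H)=g\alpha(H)$ and $S(H)=\alpha(H)$, and likewise for $\fc$. Directly from the definition,
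\begin{equation}\label{eq:gap}
\fcp(\mathcal P;g)\ge\fcp(\mathcal P,\tau,\sigma)\qquad\text{if }\tau\ge g\sigma.
\end{equation}
Formulation complexity does not increase when we discard instances or replace $G$ by an induced subgraph.

The \emph{slack matrix} has a row for each sound instance and a column for each feasible solution. Its entries are $C(H)-\val_H(X)$ for maximization, and the negatives of these for minimization. The \emph{psd rank} of a matrix $M$ is the least $r$ for which $M(i,j)=\tr[A_iB_j]$ with $A_i,B_j\in\PSD^r$. We need the following part of the factorization theorem.

\begin{theorem}[{\cite[Theorem~3.5]{BPZ}}]\label{thm:factor}
The slack matrix has psd rank at most $\fcp(\mathcal P,C,S)+1$. Moreover, $\fcp(\mathcal P,C,S)\le\fc(\mathcal P,C,S)$.
\end{theorem}

Accordingly, we state lower bounds for SDPs and upper bounds for LPs.

\section{Factorizations of slack matrices under noise}\label{sec:noise}

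Our instances will be indexed by $b\in\Omega^N$, where $\Omega=\F^k$. Expectations over $b$ are uniform. For $\xi\in\Omega^N$ let $\chi_\xi(b)=(-1)^{\sum_j\xi_j\cdot b_j}$, and let $|\xi|$ be the number of $j\in[N]$ with $\xi_j\ne0$. Every matrix-valued function $R$ on $\Omega^N$ has a Fourier expansion $R=\sum_\xi\chi_\xi\widehat R_\xi$. We write $R^{=\ell}$ and $R^{\le\ell}$ for the parts with $|\xi|=\ell$ and $|\xi|\le\ell$, and say that $R$ has \emph{degree} at most $\ell$ if $R=R^{\le\ell}$. We put $\norm R_a=(\E_b\norm{R(b)}_F^a)^{1/a}$, where $\norm{\cdot}_F$ is the Frobenius norm.

The noise operator is $T_\rho R=\sum_\ell\rho^\ell R^{=\ell}$. For $0\le\rho\le1$, the value $T_\rho R(b)$ is the expectation of $R$ when each $b_j$ is independently kept with probability $\rho$ and resampled uniformly otherwise.

A random $z\in\Omega^N$ is \emph{$D$-wise uniform} if $\E\chi_\xi(z)=0$ whenever $1\le|\xi|\le D$. Then $\E f(z)=\E_bf(b)$ for every $f$ of degree at most $D$.

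\subsection{Square roots of low degree}

We first show that a noisy psd-valued function has a Gram matrix whose Schatten norm stays small when high degrees are given exponentially large weights.

\begin{lemma}[Weighted Gram matrix]\label{lem:gram}
Let $1<p\le2$, $\lambda\ge1$ and $0\le\lambda\rho\le(p-1)/p$. Put $\psi_\xi=\lambda^{-|\xi|/2}\chi_\xi$. For every $F\colon\Omega^N\to\PSD^r$ there is a psd matrix $Q=(Q_{\xi\eta})_{\xi,\eta\in\Omega^N}$ with $r\times r$ blocks such that
\[
T_\rho F=\sum_{\xi,\eta}\psi_\xi\psi_\eta Q_{\xi\eta}
\qquad\text{and}\qquad
\tr Q^p\le\E_b\tr F(b)^p.
\]
\end{lemma}

\begin{proof}
We begin with $N=1$. Let
\[
A=\E F,\qquad B(b)=F(b)^{1/2},\qquad\bar B=\E B,\qquad V=\E(B-\bar B)^2=A-\bar B^2.
\]
The $2r\times r$ matrices
\[
R(b)=\begin{pmatrix}\sqrt{1-\rho}\,A^{1/2}\\ \sqrt\rho\,B(b)\end{pmatrix}
\]
satisfy $R^\top R=(1-\rho)A+\rho F=T_\rho F$. Let $K$ be the horizontal concatenation of the matrices $\lambda^{|\xi|/2}\widehat R_\xi$ for $\xi\in\Omega$. Then $Q=K^\top K$ satisfies the required identity. It has the same nonzero eigenvalues as $KK^\top$, and Parseval's identity gives
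\[
KK^\top=X+Y,\qquad X=\widehat R_0\widehat R_0^\top,\qquad Y=0\oplus\lambda\rho V.
\]
Since $\widehat R_0^\top\widehat R_0=A-\rho V\preceq A$, we have $\tr X^p\le\tr A^p$. A psd matrix with $2\times2$ block structure is dominated by twice its block diagonal. Using $\rho\le\lambda\rho\le1/2$, we get
\[
X+Y\preceq2(1-\rho)A\oplus(2\rho\bar B^2+\lambda\rho V)\preceq2A\oplus A.
\]
The function $Z\mapsto\tr Z^p$ is convex, and $Z\mapsto Z^{p-1}$ is operator monotone by the L\"owner--Heinz theorem. Therefore
\begin{equation}\label{eq:onestep}
\tr Q^p\le\tr X^p+p\tr[(X+Y)^{p-1}Y]\le\tr A^p+p\lambda\rho\tr[A^{p-1}V].
\end{equation}

To bound the last term we use the scalar inequality
\begin{equation}\label{eq:scalar}
(p-1)a^{p-1}(\sqrt f-\sqrt a)^2\le f^p-a^p-pa^{p-1}(f-a)\qquad(a,f\ge0).
\end{equation}
By homogeneity and continuity it suffices to check $a=1$ and $f>0$. There it follows from $f^p\ge f+(p-1)f\ln f$ and $f\ln f\ge2f-2\sqrt f$. Now fix $b$, and take orthonormal eigenbases $(u_i)$ of $F=F(b)$ and $(w_j)$ of $A$, with eigenvalues $f_i$ and $a_j$. Summing \eqref{eq:scalar} for the pairs $(f_i,a_j)$ with weights $\langle u_i,w_j\rangle^2$ yields
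\[
(p-1)\tr[A^{p-1}(B-A^{1/2})^2]\le\tr F^p-\tr A^p-p\tr[A^{p-1}(F-A)].
\]
The last term has mean zero over $b$. Also $\E(B-A^{1/2})^2=V+(\bar B-A^{1/2})^2\succeq V$. Hence
\[
(p-1)\tr[A^{p-1}V]\le\E\tr F^p-\tr A^p.
\]
Since $p\lambda\rho\le p-1$, this and \eqref{eq:onestep} settle the case $N=1$, for every $r$.

For $N>1$ we use induction. For each $y\in\Omega$, the function $F(\cdot,y)$ on $\Omega^{N-1}$ has a matrix $Q'(y)$ as in the statement. Apply the case $N=1$ to the psd-valued function $y\mapsto Q'(y)$, and call the result $Q$. Then $\tr Q^p\le\E_y\tr Q'(y)^p\le\E\tr F^p$. By linearity,
\[
T_\rho F(b',y)=\sum_{\xi',\eta'\in\Omega^{N-1}}\psi_{\xi'}(b')\psi_{\eta'}(b')\bigl(T_\rho Q'(y)\bigr)_{\xi'\eta'}
=\sum_{\xi,\eta\in\Omega^N}\psi_\xi(b',y)\psi_\eta(b',y)Q_{\xi\eta}.\qedhere
\]
\end{proof}

The next lemma is a vector-valued form of an inequality of Bourgain~\cite{Bou}. It matters for us that the constant does not depend on $|\Omega|$.

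\begin{lemma}\label{lem:level}
Every matrix-valued function $R$ on $\Omega^N$ satisfies $\norm{R^{=\ell}}_6\le80^\ell\norm R_6$.
\end{lemma}

\begin{proof}
For vectors $a,x$ in a complex Hilbert space, put $w=2\operatorname{Re}\langle a,x\rangle+\norm x^2$ and $\mu=\max\{\norm a,\norm x\}$. Expanding $(\norm a^2+w)^3$ gives
\[
D(a,x):=\norm{a+x}^6-\norm a^6-6\norm a^4\operatorname{Re}\langle a,x\rangle
=3\norm a^4\norm x^2+w^2\bigl(2\norm a^2+\norm{a+x}^2\bigr).
\]
We claim that
\[
\tfrac1{100}\mu^4\norm x^2\le D(a,x)\le57\mu^4\norm x^2.
\]
The upper bound follows from $|w|\le3\mu\norm x$. If $\norm x\le4\norm a$, the first summand gives the lower bound. Otherwise $w\ge\norm x^2/2$ and $\norm{a+x}\ge3\norm x/4$, and the second summand gives it.

Thus $D(a,\zeta x)\le D(a,x)$ for all complex $\zeta$ with $|\zeta|\le1/80$. If $X$ is a random vector of mean zero, it follows that $\E\norm{a+\zeta X}^6\le\E\norm{a+X}^6$. Applying this to one coordinate at a time shows $\norm{T_\zeta R}_6\le\norm R_6$. The lemma follows from the triangle inequality and
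\[
R^{=\ell}=\frac{80^\ell}{2\pi}\int_0^{2\pi}e^{-i\ell\phi}\,T_{e^{i\phi}/80}R\,d\phi.\qedhere
\]
\end{proof}

Call a pair $(d,\rho)$ \emph{admissible} if $d$ is an integer and
\[
1\le d\le N/4,\qquad0<\rho\le\frac{2^{-80}}{\ln(e2^kN/d)}.
\]

\begin{proposition}[Approximate square root]\label{prop:root}
Let $(d,\rho)$ be admissible and $r\le2^d$. Let $F\colon\Omega^N\to\PSD^r$ satisfy $\tr F(b)\le1$ for all $b$. Then there is a matrix-valued function $\widetilde R$ of degree at most $d$ with $\norm{T_\rho F-\widetilde R^\top\widetilde R}_2\le16^{-d}$.
\end{proposition}

\begin{proof}
Put $q=\ln(e2^kN/d)\ge2$. Lemma~\ref{lem:gram}, with $\lambda=2^{80}$ and $p=q/(q-1)$, provides $Q$ with $\tr Q^p\le1$. Let $K_\xi$ be the block columns of $Q^{1/2}$, and let $R=\sum_\xi\psi_\xi K_\xi$. Then $R^\top R=T_\rho F$, so $\norm{R(b)}_F\le1$ for every $b$.

Let $d<\ell\le N$. The number of $\xi$ with $|\xi|=\ell$ is at most $(e2^kN/\ell)^\ell\le e^{q\ell}$. H\"older's inequality for Schatten norms, applied to $Q$ and the projection onto these blocks, gives
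\[
\norm{R^{=\ell}}_2^2=\lambda^{-\ell}\sum_{|\xi|=\ell}\tr Q_{\xi\xi}\le\lambda^{-\ell}(re^{q\ell})^{1/q}\le2^{-77\ell}.
\]
By Cauchy--Schwarz, Lemma~\ref{lem:level} and $80^3<2^{19}$,
\[
\norm{R^{=\ell}}_4^4\le\norm{R^{=\ell}}_2\,\norm{R^{=\ell}}_6^3\le2^{-38\ell}2^{19\ell}\le16^{-4\ell}.
\]
Let $\widetilde R=R^{\le d}$. Summing over $\ell>d$ gives $\norm{R-\widetilde R}_4\le16^{-d}/15$, and in particular $\norm{\widetilde R}_4\le2$. Hence
\[
\norm{R^\top R-\widetilde R^\top\widetilde R}_2\le\norm{R-\widetilde R}_4\bigl(\norm R_4+\norm{\widetilde R}_4\bigr)\le16^{-d}.\qedhere
\]
\end{proof}

\subsection{From square roots to formulation complexity}

Suppose that a solution can be planted in a $4d$-wise uniform instance. The next theorem says that a small formulation cannot certify, on an average instance, a bound much below the value that the planted solution retains under noise.

\begin{theorem}\label{thm:average}
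Let $(d,\rho)$ be admissible and let $\mathcal S$ be a finite set. Let $C\colon\Omega^N\to\mathbb R$ be arbitrary, and let $v_s\colon\Omega^N\to\mathbb R$ have degree at most $2d$ for each $s\in\mathcal S$. Suppose that the matrix $M(b,s)=C(b)-v_s(b)$ has entries in $[0,1]$ and psd rank at most $2^d$. Then for every random pair $(z,s)\in\Omega^N\times\mathcal S$ in which $z$ is $4d$-wise uniform,
\[
\E_bC(b)\ge\E_{z,s}T_\rho v_s(z)-8^{-d}.
\]
\end{theorem}

\begin{proof}
First we find a factorization $M(b,s)=\tr[F(b)B_s]$ of size $r\le2^d$ with $\tr F(b)\le1$ and $\tr B_s\le r$. Such rescalings go back to \cite{BDP}. For $M=0$ there is nothing to do. Otherwise start from any factorization of size at most $2^d$, and restrict it to the span of the ranges of the $B_s$. A matrix $B_*$ of maximum determinant in the convex hull of the $B_s$ is then invertible. Replacing $B_s$ by $B_*^{-1/2}B_sB_*^{-1/2}$ and $F$ by $B_*^{1/2}FB_*^{1/2}$, we may assume that $B_*$ is the identity. Now $\tr F(b)$ is a convex combination of entries of $M$, so it is at most $1$. The derivative of $\ln\det$ at the identity in the direction of $B_s-B_*$ is $\tr B_s-r$, which is nonpositive by maximality.

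Take $\widetilde R$ from Proposition~\ref{prop:root}, and let $Z=(T_\rho F)^{\le2d}-\widetilde R^\top\widetilde R$. Since $\widetilde R^\top\widetilde R$ has degree at most $2d$, we have $Z=(T_\rho F-\widetilde R^\top\widetilde R)^{\le2d}$, and so $\norm Z_2\le16^{-d}$. The function $\norm{Z(\cdot)}_F^2$ has degree at most $4d$. Therefore
\[
\E\norm{Z(z)}_F\le\bigl(\E\norm{Z(z)}_F^2\bigr)^{1/2}=\norm Z_2\le16^{-d}.
\]
For each fixed $s$, apply $T_\rho$ to the identity $C-v_s=\tr[FB_s]$ and truncate to degree $2d$. This gives, at every point $z$,
\[
(T_\rho C)^{\le2d}(z)-T_\rho v_s(z)=\tr[\widetilde R(z)^\top\widetilde R(z)B_s]+\tr[Z(z)B_s]\ge-2^d\norm{Z(z)}_F.
\]
Take expectations over $(z,s)$. The first term on the left has expectation $\E_bC(b)$, because $z$ is $2d$-wise uniform.
\end{proof}

\begin{corollary}\label{cor:graphs}
Let $(d,\rho)$ be admissible and let $G$ be a graph with at most $2^{d-1}$ vertices. For $b\in\Omega^N$ let $H_b$ be an induced subgraph of $G$ with exactly $\nu\ge1$ vertices and maximum degree at most $\Delta$. Let $(z,I)$ be a random pair such that $z$ is $4d$-wise uniform, $I$ is an independent set of $G$, and $v_I(b)=|I\cap V(H_b)|/\nu$ always has degree at most $2d$ in $b$. If $0\le\sigma\le\tau\le1$ and
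\begin{equation}\label{eq:criterion}
\tau+\Pr_b[\alpha(H_b)>\sigma\nu]+8^{-d}<\E T_\rho v_I(z),
\end{equation}
then $\fcp(\IS_\Delta(G),\tau,\sigma)$ and $\fcp(\VC_\Delta(G),1-\tau,1-\sigma)$ are both at least $2^{d-1}$.
\end{corollary}

\begin{proof}
Vertex covers are the complements of independent sets, so the two problems have the same slack matrix. Suppose that one of them has a formulation of size less than $2^{d-1}$. Put $C(b)=\tau$ if $\alpha(H_b)\le\sigma\nu$, and $C(b)=1$ otherwise. The matrix $C(b)-v_I(b)$ has entries in $[0,1]$. Its rows of the first kind form a matrix of psd rank at most $2^{d-1}$, by Theorem~\ref{thm:factor}. The remaining rows have the diagonal factorization
\[
1-v_I(b)=\frac1\nu\sum_{u\in V(G)}\mathbf 1[u\in V(H_b)]\,\mathbf 1[u\notin I]
\]
of size at most $2^{d-1}$. So the whole matrix has psd rank at most $2^d$, and Theorem~\ref{thm:average} contradicts \eqref{eq:criterion}.
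\end{proof}

\section{Inapproximability of \IS}\label{sec:IS}

\subsection{A conflict graph with fixed scopes}

Fix integers $k\ge100$, $3\le t\le k$ and $m\ge1$. There is a subspace $P\subseteq\Omega=\F^k$ with $|P|\le2k^{t-2}$ such that every nonzero vector of $P^\perp$ has at least $t$ nonzero entries. This is the Varshamov bound. Indeed, let $k^{t-2}<2^a\le2k^{t-2}$, and greedily choose $k$ columns in $\F^a$, none of which is a sum of at most $t-2$ earlier ones. At most $k^{t-2}$ vectors are excluded at each step, and we let $P$ be the row space. Put
\begin{equation}\label{eq:parameters}
\theta=\frac{|P|}{2^k},\qquad N=\frac{km}\theta,\qquad
d=\left\lfloor\frac m4\,2^{-10k/(t-2)}\right\rfloor,\qquad\rho=\frac{2^{-84}}k.
\end{equation}
If $d\ge1$, then $(d,\rho)$ is admissible: we have $4d\le m\le N$ and $d\ge m2^{-10k}/8$, so that $e2^kN/d\le8ek2^{12k}\le e^{16k}$.

We use $km$ binary variables $x_{i,u}$, where $i\in[k]$ and $u\in[m]$. Constraint $j\in[N]$ has a \emph{scope} $\varphi_j\colon[k]\to[m]$ and reads $x|_j=(x_{i,\varphi_j(i)})_{i\in[k]}\in\Omega$. Given right-hand sides $b\in\Omega^N$, it is \emph{satisfied} if $x|_j\in b_j+P$. Let $\sat_b(x)$ be the number of satisfied constraints.

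The \emph{planted pair} $(z,x)$ is obtained by choosing $x$ and $p_1,\dots,p_N\in P$ independently and uniformly, and setting $z_j=x|_j+p_j$. Thus $\sat_z(x)=N$.

\begin{lemma}\label{lem:scopes}
The scopes can be chosen so that
\begin{enumerate}
\item the planted vector $z$ is $4d$-wise uniform;
\item every constraint shares a variable with at most $8k^2/\theta$ others;
\item $\Pr_b[\max_x\sat_b(x)>3km]\le8^{-m}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $2N$ scopes independently and uniformly. Call $\xi\in(P^\perp)^{2N}$ a \emph{dependency} if the linear form $\sum_j\xi_j\cdot x|_j$ vanishes identically. Fix $\xi\in(P^\perp)^{2N}$ with $|\xi|=\ell$, where $1\le\ell\le4d$. Let $\ell_i\le\ell$ be the number of $j$ for which the $i$-th entry of $\xi_j$ is nonzero, so that $\sum_i\ell_i\ge t\ell$. If $\xi$ is a dependency, then for every $i$ the corresponding $\ell_i$ values $\varphi_j(i)$ split into pairs of equal values. A union bound over pairings shows that this has probability at most $(\ell/m)^{\ell_i/2}$, and these events are independent for different $i$. The expected number of dependencies with $|\xi|=\ell$ is therefore at most
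\[
\binom{2N}\ell2^{k\ell}\Bigl(\frac\ell m\Bigr)^{t\ell/2}
\le\Bigl(2ek4^k\Bigl(\frac\ell m\Bigr)^{(t-2)/2}\Bigr)^\ell
\le\bigl(2ek4^k2^{-5k}\bigr)^\ell\le8^{-\ell}.
\]
With probability at least $6/7$ there is no dependency with $1\le|\xi|\le4d$.

Two scopes share a variable with probability at most $k/m$. With probability at least $1/2$, at most $8N^2k/m$ ordered pairs do so. Fix an outcome with both properties. At least $N$ of its scopes share a variable with at most $8Nk/m=8k^2/\theta$ others, and we keep $N$ of these. This gives (ii). It also gives (i), since $\E\chi_\xi(z)=0$ unless $\xi$ is a dependency.

For fixed $x$, the variable $\sat_b(x)$ is binomial with parameters $N$ and $\theta$. Hence $\E_b2^{\sat_b(x)}\le e^{km}$. By Markov's inequality and a union bound over $x$, the probability in (iii) is at most $2^{km}e^{km}2^{-3km}=(e/4)^{km}\le8^{-m}$.
\end{proof}

Fix such scopes, and let $G(k,t,m)$ be the conflict graph of \emph{all} their local assignments. Its vertices are the pairs $(j,a)\in[N]\times\Omega$, read as the partial assignments $x|_j=a$. Two vertices are adjacent if they give different values to some variable. The graph has $2^kN\le km4^k$ vertices and does not depend on $b$.

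\begin{proposition}\label{prop:IS}
Let $G=G(k,t,m)$ and $\Delta\ge9k^22^k$. If $|V(G)|\le2^{d-1}$ and $1\le g\le2^{k-88}k^{1-t}$, then $\fcp(\IS_\Delta(G);g)\ge2^{d-1}$.
\end{proposition}

\begin{proof}
Let $H_b$ be induced by the vertices $(j,a)$ with $a\in b_j+P$. It has $\nu=N|P|=km2^k$ vertices. Its maximum degree is at most $(8k^2/\theta+1)|P|\le\Delta$.

For an assignment $x$, the set $I_x=\{(j,x|_j):j\in[N]\}$ is independent, and $|I_x\cap V(H_b)|=\sat_b(x)$. Every independent set consists of mutually consistent partial assignments, so it lies in some $I_x$. Thus $\alpha(H_b)=\max_x\sat_b(x)$.

We apply Corollary~\ref{cor:graphs} to $(z,I_x)$, where $(z,x)$ is the planted pair, with
\[
\sigma=3\cdot2^{-k},\qquad\tau=\frac\rho{2|P|},\qquad\text{so that}\qquad\frac\tau\sigma\ge\frac{2^{k-84}}{12k^{t-1}}\ge g.
\]
The function $v_{I_x}(b)=\sat_b(x)/\nu$ has degree at most $1$. A constraint stays satisfied when the noise keeps its right-hand side, so $T_\rho v_{I_x}(z)\ge\rho N/\nu=2\tau$. Since $2^k\le|V(G)|\le2^{d-1}$, we have $m\ge d>k\ge100$. Lemma~\ref{lem:scopes}(iii) now gives
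\[
\Pr_b[\alpha(H_b)>\sigma\nu]+8^{-d}\le2\cdot8^{-k}<\frac{2^{-85}}{k2^k}\le\tau.
\]
This verifies \eqref{eq:criterion}, and \eqref{eq:gap} finishes the proof.
\end{proof}

\subsection{Size versus approximation factor}

We now choose $t$ to balance the loss $k^t$ in the factor against the loss $2^{O(k/t)}$ in $d$.

\begin{theorem}[Main theorem]\label{thm:IS}
There is an absolute constant $c$ such that the following holds with $\Lambda(g)=2^{c\sqrt{\log g\,\log\log g}}$. For every $n$ there is a graph $G$ on $n$ vertices such that
\[
\fc(\IS(G);g)\ge\fcp(\IS(G);g)\ge2^{n/(g^2\Lambda(g))}
\]
for all $g\ge4$ with $g^2\Lambda(g)\le n$.
\end{theorem}

\begin{proof}
For $k\ge100$ put
\[
t_k=2+\bigl\lceil\sqrt{k/\log k}\,\bigr\rceil,\qquad m_k=\bigl\lfloor n/(k^34^k)\bigr\rfloor.
\]
If $m_k\ge1$, the graph $G_k=G(k,t_k,m_k)$ has at most $n/k^2$ vertices. Let $G$ be the disjoint union of these graphs, padded with isolated vertices to $n$ vertices.

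Given $g$, put $s=\sqrt{\log g\,\log\log g}\ge1$ and $w=n/(g^2\Lambda(g))\ge1$. Let $k\ge100$ be least with $2^{k-88}k^{1-t_k}\ge g$. Both $t_k\log k$ and $k/(t_k-2)$ are $O(\sqrt{k\log k})$. Minimality first gives $k=O(\log g)$, and then $k\le\log g+O(s)$. Hence there is an absolute constant $c_0$ with
\[
4k^34^k2^{10k/(t_k-2)}\le g^22^{c_0s}.
\]
The parameter $d$ that \eqref{eq:parameters} assigns to $(k,t_k,m_k)$ therefore satisfies
\[
d-1\ge\frac n{g^22^{c_0s}}-3\ge w\bigl(2^{(c-c_0)s}-3\bigr)\ge w(1+2s^2+cs),
\]
where the last step holds for all $s\ge1$ if $c$ is large enough. The right-hand side is at least $w$, and it is also at least $\log w+2\log g+cs=\log n$. In particular $m_k\ge1$ and $|V(G_k)|\le2^{d-1}$. Proposition~\ref{prop:IS} gives the lower bound $2^{d-1}\ge2^w$ for $G_k$, and hence for $G$.
\end{proof}

For the matching upper bound we add all small independent sets to the greedy decomposition used in \cite{FJ,Bazzi}.

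\begin{proposition}\label{prop:upper}
For every graph $G$ on $n$ vertices and every $g\ge2$,
\[
\fc(\IS(G);g)\le3n+1+g^{2+32n/g^2}.
\]
\end{proposition}

\begin{proof}
Let $\beta=\lfloor g/2\rfloor\ge g/4$ and $s=\lceil n/\beta^2\rceil$. Repeatedly remove an independent set with more than $n/\beta$ vertices, for as long as one exists. At most $\min\{\beta,n\}$ sets are removed. Let $\mathcal J$ consist of these sets and of all independent sets with at most $s$ vertices. Then
\[
|\mathcal J|\le n+(en/s)^s\le n+(e\beta^2)^s\le n+g^{2+32n/g^2}.
\]
An independent set has at most $n/\beta\le\beta s$ vertices outside the removed sets, so it is covered by at most $2\beta$ members of $\mathcal J$. Hence its incidence vector $x$ extends to a solution of
\[
0\le x_u\le\sum_{J\ni u}y_J\quad(u\in V(G)),\qquad y_J\ge0\quad(J\in\mathcal J),\qquad\sum_Jy_J\le2\beta.
\]
Every solution of this system satisfies $\sum_{u\in V(H)}x_u\le\sum_Jy_J|J\cap V(H)|\le g\alpha(H)$.
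\end{proof}

\begin{corollary}
The following hold in the worst case over $n$-vertex graphs, both for LP and for SDP formulations of \IS.
\begin{enumerate}
\item For fixed $0<\varepsilon<1/2$, the least size achieving a factor of $n^{1/2-\varepsilon}$ is $2^{n^{2\varepsilon+o(1)}}$.
\item The best factor achievable in polynomial size lies between $\sqrt n/2^{O(\sqrt{\log n\log\log n})}$ and $O(\sqrt n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), put $g=n^{1/2-\varepsilon}$ in Theorem~\ref{thm:IS} and Proposition~\ref{prop:upper}. For (ii), the theorem with $g=\sqrt n/\Lambda(n)$ gives the superpolynomial bound $2^{\Lambda(n)}$, and the proposition with $g=\sqrt n$ gives polynomial size.
\end{proof}

\subsection{Bounded degree}

On instances of maximum degree $\Delta$, the cube $[0,1]^{V(G)}$ achieves a factor of $\Delta+1$. Formulations of subexponential size can gain only a polylogarithmic factor over it.

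\begin{theorem}\label{thm:degree}
There is an absolute constant $c'>0$ with the following property. For every sufficiently large $\Delta$ and every $n\ge n_0(\Delta)$ there is a graph $G$ on $n$ vertices with
\[
\fcp\bigl(\IS_\Delta(G);\,c'\Delta/\log^4\Delta\bigr)\ge2^{n/\Delta^{12}}.
\]
\end{theorem}

\begin{proof}
Take $t=3$, the largest $k$ with $9k^22^k\le\Delta$, and $m=\lfloor n/(k4^k)\rfloor$. Then $2^{k-88}k^{-2}=\Omega(\Delta/\log^4\Delta)$. For large $n$,
\[
d-1\ge\frac n{4k2^{12k}}-3\ge\frac n{\Delta^{12}}\ge\log n.
\]
Apply Proposition~\ref{prop:IS} and pad $G(k,3,m)$ with isolated vertices.
\end{proof}

\section{Inapproximability of \VC}

We will apply the reduction of \cite{OAI} to a single Label Cover instance that contains every choice of right-hand sides. We first describe the reduction and state the two results that we import.

\subsection{The graph of a Label Cover instance}

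A \emph{Label Cover instance} $\Phi$ has disjoint sets $\mathcal L,\mathcal R$ of left and right nodes, finite alphabets $\Sigma_{\mathcal L},\Sigma_{\mathcal R}$, and a list of edges. An edge $e$ joins a left node to a right node and carries a map $\pi_e\colon\Sigma_{\mathcal L}\to\Sigma_{\mathcal R}$. An assignment of symbols to the nodes satisfies $e$ if $\pi_e$ sends the left symbol to the right symbol. The \emph{value} of $\Phi$ is the largest fraction of edges satisfied by one assignment. For $W\subseteq\mathcal L$, let $\Phi[W]$ be the instance induced by $W\cup\mathcal R$. In the \emph{$u$-fold repetition} of $\Phi$, nodes, symbols and edges are replaced by $u$-tuples, and the maps act coordinatewise.

\begin{theorem}[Parallel repetition, \cite{Rao}]\label{thm:rao}
There is an absolute constant $c_1>0$ such that, if $\Phi$ has value at most $1-\eta$, then its $u$-fold repetition has value at most $\exp(-c_1\eta^2u)$.
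\end{theorem}

\begin{definition}[The graph $\Gamma(\Phi)$, {\cite[Section~3]{OAI}}]
Let $\mu\ge4$ be an integer and let $h$ be an even square with $\sqrt h>4\mu$. Put
\[
t_0=\frac{\sqrt h}{4\mu},\qquad
\mathcal T=\Bigl\{\frac{2i}{2h+1}:i=-h,\dots,h\Bigr\},\qquad
w=\max\{|\Sigma_{\mathcal L}|,|\Sigma_{\mathcal R}|\}^{h-1}.
\]
\begin{enumerate}
\item A \emph{query} is a tuple $(j,(q_{jl})_{l\in[h]\setminus\{j\}})$ with $j\in[h]$, where $q_{jl}\in\mathcal L$ for $l>j$ and $q_{jl}\in\mathcal R$ for $l<j$. A \emph{label} of a query is an assignment to the set of its nodes that satisfies all edges between them. The labels of each query are numbered $1,2,\dots$ lexicographically, using fixed orders of nodes and symbols. There are at most $w$ of them.
\item A \emph{compatible selection} chooses at most one label per query, so that the chosen labels agree on common nodes and their union satisfies every edge with both ends in its domain.
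\item A \emph{vertex} $v$ consists of an edge $e_{jl}$ of $\Phi$ for each pair $1\le j<l\le h$, together with weight vectors $\omega_1,\dots,\omega_h\in\mathcal T^w$. It determines one query for each $j\in[h]$, by letting $q_{jl}$ and $q_{lj}$ be the left and right ends of $e_{jl}$ for $j<l$.
\item For a compatible selection $J$, the \emph{score} $J(v)$ is $\sum_j\omega_j(i_j)$. Here $j$ runs over the queries of $v$ labeled by $J$, and $i_j$ is the number of the chosen label. Distinct vertices $v,v'$ are adjacent if and only if $|J(v)+J(v')|\le2t_0$ for every compatible selection $J$.
\end{enumerate}
\end{definition}

\begin{theorem}[\cite{OAI}]\label{thm:oai}
For every integer $\mu\ge4$ there are $h$ as above and $\sigma_0>0$ with the following properties.
\begin{enumerate}
\item The sum of $h$ independent uniform elements of $\mathcal T$ exceeds $t_0$ with probability $\kappa>\frac12-\frac1\mu$.
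\item If $\Phi$ has value at most $\sigma_0$, then $\alpha(\Gamma(\Phi))\le|V(\Gamma(\Phi))|/\mu$, whatever the alphabets of $\Phi$.
\end{enumerate}
\end{theorem}

Part (i) is the midpoint-grid tail lemma of \cite{OAI}. Part (ii) is the soundness statement established in the proof of Theorem~1.1 there, where $\mu$ and $h$ are called $m$ and $d$. Beyond these two facts we need only that the construction respects induced subinstances.

\begin{lemma}\label{lem:local}
For $W\subseteq\mathcal L$, with the orders inherited from $\Phi$, the graph $\Gamma(\Phi[W])$ is the subgraph of $\Gamma(\Phi)$ induced by the vertices all of whose edges $e_{jl}$ lie in $\Phi[W]$.
\end{lemma}

\begin{proof}
The queries of such vertices use only nodes of $W\cup\mathcal R$, and the two instances have the same edges between these nodes. So these queries have the same labels, the same numbering and the same compatible selections in both instances. Restricting a compatible selection to the queries of $v$ and $v'$ keeps it compatible and preserves both scores. Hence the adjacency tests agree.
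\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm:VC}
For every $0<\varepsilon<1/4$ there is $\delta>0$ such that for all sufficiently large $n$ there is a graph $G$ on $n$ vertices with
\[
\fcp\bigl(\VC(G),\tfrac12+\varepsilon,1-\varepsilon\bigr)\ge2^{n^\delta}.
\]
This gives an inapproximability factor of $2-O(\varepsilon)$.
\end{theorem}

\begin{proof}
Let $\mu=\lceil4/\varepsilon\rceil$, and take $h,\sigma_0,\kappa$ from Theorem~\ref{thm:oai}. We use the constraints of Lemma~\ref{lem:scopes} with $t=3$, so that $\theta\le2k/2^k$ and $\rho=2^{-84}/k$. Put $L=k^3$ and $u=k^9$, and fix $k\ge100$ so large that
\begin{equation}\label{eq:VCparameters}
3\theta L\le\frac12,\qquad
\exp\Bigl(-\frac{c_1u}{(2kL)^2}\Bigr)\le\sigma_0,\qquad
uh^2(1-\rho)^L\le\frac\varepsilon4.
\end{equation}
This is possible because all three left-hand sides tend to $0$ as $k$ grows. From now on only $m$ grows, through multiples of $L$. Thus $d=\Omega(m)$.

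\emph{The graph.} Partition the $N$ constraints into $N/L$ \emph{clauses} of $L$ constraints each. A clause is satisfied if at least one of its constraints is. Every clause has $kL$ variable occurrences, and is satisfiable for every choice of right-hand sides.

We define a Label Cover instance $\Phi$. A left node is a pair $(X,\beta)$, where $X$ is a $u$-tuple of clauses and $\beta$ gives a right-hand side to each constraint occurring in $X$. A right node is a $u$-tuple of variables. Let $\Sigma_{\mathcal R}=\F^u$ and $\Sigma_{\mathcal L}=[2^{kLu}]$. For each left node fix a surjection, called decoding, from $\Sigma_{\mathcal L}$ onto the set of $u$-tuples whose $i$-th entry is an assignment to the variables of the $i$-th clause that satisfies it under $\beta$. For each left node and each choice of one variable occurrence in each of its $u$ clauses, add an edge to the tuple of chosen variables. Its map decodes the left symbol and reads off the $u$ chosen bits.

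Let $G=\Gamma(\Phi)$. Since $\Phi$ has at most $(kN)^u2^{kLu}$ edges, $G$ has at most $m^{c_2}$ vertices for a constant $c_2=c_2(\varepsilon)$. For $b\in\Omega^N$, let $W_b$ be the set of left nodes $(X,\beta)$ in which $\beta$ agrees with $b$, and let $H_b=\Gamma(\Phi[W_b])$. By Lemma~\ref{lem:local}, $H_b$ is an induced subgraph of $G$. Each $\Phi[W_b]$ has exactly $(kN)^u$ edges, so all $H_b$ have the same number $\nu$ of vertices.

\emph{Soundness.} Suppose that $\max_x\sat_b(x)\le3km=3\theta N$. Then every $x$ satisfies at most a fraction $3\theta L\le1/2$ of the clauses. Consider the game that picks a clause and one of its variable occurrences, and compares a satisfying assignment of the clause with a value of the variable. Its value is at most $1-1/(2kL)$. Up to duplicated symbols, $\Phi[W_b]$ is the $u$-fold repetition of this game. By Theorem~\ref{thm:rao} and \eqref{eq:VCparameters} it has value at most $\sigma_0$, so $\alpha(H_b)\le\varepsilon\nu$ by Theorem~\ref{thm:oai}(ii). Lemma~\ref{lem:scopes}(iii) thus gives
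\begin{equation}\label{eq:VCsound}
\Pr_b[\alpha(H_b)>\varepsilon\nu]\le8^{-m}.
\end{equation}

\emph{Completeness.} For an assignment $x$, let $W^x$ be the set of left nodes $(X,\beta)$ such that $x$ satisfies every clause of $X$ under $\beta$. Give each of these nodes a symbol that decodes to the restrictions of $x$, and give each right node its values under $x$. This satisfies all edges of $\Phi[W^x]$. It therefore defines a compatible selection $J_x$ for $\Phi$, which labels all queries with nodes in $W^x\cup\mathcal R$.

Let $I_x$ be the set of vertices $v$ of $G$ whose edges $e_{jl}$ all lie in $\Phi[W^x]$ and which have $J_x(v)>t_0$. Any two of them have total score above $2t_0$, so $I_x$ is independent. It does not depend on $b$.

Let $f_x(b)$ be the fraction of clauses that $x$ satisfies under $b$. This function of $b$ has degree at most $L$. A uniform vertex of $H_b$ involves $u\binom h2$ independent uniform clauses, and its edges lie in $\Phi[W^x]$ exactly when $x$ satisfies all of these clauses. Given such edges, its score is a sum of $h$ independent uniform elements of $\mathcal T$. Hence
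\[
v_{I_x}(b)=\frac{|I_x\cap V(H_b)|}\nu=\kappa\,f_x(b)^{u\binom h2}\ge\kappa-uh^2\bigl(1-f_x(b)\bigr).
\]
In particular $v_{I_x}$ has degree at most $Luh^2$, which is at most $2d$ for large $m$. For the planted pair $(z,x)$, a clause can fail under noise only if all $L$ of its right-hand sides are resampled. So $T_\rho f_x(z)\ge1-(1-\rho)^L$, and by \eqref{eq:VCparameters},
\begin{equation}\label{eq:VCcomplete}
T_\rho v_{I_x}(z)\ge\kappa-\frac\varepsilon4\ge\frac12-\frac\varepsilon2.
\end{equation}

For large $m$ we have $|V(G)|\le2^{d-1}$, and \eqref{eq:VCsound} and \eqref{eq:VCcomplete} imply \eqref{eq:criterion} with $\tau=\frac12-\varepsilon$ and $\sigma=\varepsilon$. Corollary~\ref{cor:graphs}, with $\Delta=|V(G)|$, gives the lower bound $2^{d-1}=2^{\Omega(m)}$. Given $n$, take the largest multiple $m$ of $L$ with $m^{c_2}\le n$ and pad $G$ with isolated vertices. The theorem follows with $\delta=1/(2c_2)$.
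\end{proof}

\section{Final Remarks}

Three questions remain open.
\begin{enumerate}[leftmargin=2em]
\item The exponents in Theorem~\ref{thm:IS} and Proposition~\ref{prop:upper} differ by a factor of $2^{O(\sqrt{\log g\log\log g})}$. We do not know whether this can be made polylogarithmic in $g$, even for LPs.
\item The scopes in Lemma~\ref{lem:scopes} are random, so our graphs are not explicit. For fixed factors, \cite[Theorem~B.1]{BI} gives a deterministic construction. Can this be done for polynomial factors?
\item The factor in Theorem~\ref{thm:VC} is optimal, but its instances have unbounded degree, unlike those of \cite[Theorem~5.3]{BPZ}, and $\delta$ is small. We have not determined the size needed for \VC{} at factors close to $2$.
\end{enumerate}

\end{document}
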